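\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}

\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\Set}{\mathrm{Set}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{Asymptotic study of graph classes of bounded tree-width}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every addable minor-closed class of graphs with a planar excluded minor is subcritical. This is the direction of a conjecture of Noy that remained open, and we establish it for unlabelled as well as for labelled graphs. Hence the number of unlabelled graphs on $n$ vertices in such a class, and the number of labelled ones divided by $n!$, are both of the form
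$$
c\,n^{-5/2}\gamma^n\,(1+o(1)).
$$
In particular this holds for the graphs of tree-width at most $k$, for every $k\ge1$. The same is true for every block-stable class of bounded tree-width that is closed under contractions, closed under topological minors, or definable in counting monadic second-order logic. It is false for arbitrary block-stable classes of tree-width two.
\end{abstract}

\maketitle

\section{Introduction}

Labelled planar graphs were counted asymptotically by Gim\'enez and Noy~\cite{GN}, and the answer has the subexponential term $n^{-7/2}$. For forests, outerplanar graphs and series-parallel graphs~\cite{BGKN} this term is $n^{-5/2}$. Drmota, Fusy, Kang, Kraus and Ru\'e~\cite{DFKKR} showed that $n^{-5/2}$ appears in all \emph{subcritical} classes, labelled or unlabelled. They verified subcriticality for cacti, outerplanar and series-parallel graphs, and for classes with finitely many $3$-connected components (see also~\cite{GNR}). Later examples, in the labelled setting, include chordal planar graphs~\cite{CNR} and chordal graphs of bounded tree-width~\cite{CDNR}. In all these cases the verification starts from explicit equations for the counting series of the $2$-connected graphs.

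Noy~\cite{Noy} conjectured that an addable minor-closed class of labelled graphs is subcritical if and only if it has a planar excluded minor, which by~\cite{RS} means that it has bounded tree-width. Georgakopoulos and Wagner~\cite{GW} disproved the ``only if'' part and left the ``if'' part open. The basic case is the class of all graphs of tree-width at most $k$. Baste, Noy and Sau~\cite{BNS} determined its labelled growth rate up to a factor of order $\log k$, and Zou, Wang, Chang, Wang and Ku\v{z}elka~\cite{ZWCWK} recently gave a polynomial-time algorithm for the exact labelled numbers. The asymptotic enumeration for $k\ge3$ is recorded as open in~\cite{CDNR,ZWCWK}.

In this paper we prove the ``if'' part of Noy's conjecture, together with its unlabelled analogue, for a wider family of classes. Let $\cG$ be a block-stable class of bounded tree-width that is closed under edge contractions, or closed under topological minors, or definable in counting monadic second-order logic. We show (Theorem~\ref{thm:main}) that $\cG$ is subcritical in both settings. Therefore the numbers $g_n$ and $\widetilde g_n$ of its labelled and unlabelled graphs on $n$ vertices satisfy
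$$
g_n=c\,n^{-5/2}\gamma^n\,n!\,(1+o(1)),\qquad
\widetilde g_n=\widetilde c\,n^{-5/2}\,\widetilde\gamma^{\,n}\,(1+o(1))
$$
for positive constants $c,\gamma,\widetilde c,\widetilde\gamma$. A corrected form of the conjectured equivalence follows: an addable minor-closed class excludes a planar graph if and only if all its addable minor-closed subclasses are subcritical. We also show that the second derivative of the block series $B(y)$ diverges at a finite radius of convergence $\eta$, at least as fast as $(\eta-y)^{-1/2}$ along a sequence. This exponent is best possible.

The proof uses no equation for $B(y)$. We cut a block along small minimal separators, in a way that need not be unique. A piece lying between two cuts is completed to a block of the class by adding a bounded number of vertices, and two marked vertices of that block determine the piece up to a bounded number of choices. So the total weight of such pieces is controlled by $B''$. If it is finite at some point, then gluing the pieces back together in all possible ways shows that $B$ converges beyond that point. The argument is insensitive to symmetries, and for this reason it also applies to unlabelled graphs.

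The model for this scheme is the tree-graph inequality of Aizenman and Newman~\cite{AN} in percolation, by which a finite expected cluster size forces an exponential tail. We also use known ideas from algorithmic graph theory: minimal triangulations~\cite{PS,BT}, the bound of Fomin and Villanger~\cite{FV} on connected sets with few neighbours, and the replacement of one side of a separation by a bounded representative~\cite{Cou,BFLPST}.

\medskip\noindent
\textbf{Outline of the paper.} Section~\ref{sec:pre} recalls subcriticality and introduces weights and reducible classes. Section~\ref{sec:tools} contains the main estimate. It is applied to labelled graphs in Section~\ref{sec:lab} and to unlabelled graphs in Section~\ref{sec:unl}. In Section~\ref{sec:ex} we check that the classes named above are reducible, and we show that bounded tree-width alone is not enough. Section~\ref{sec:limit} lists consequences for random graphs.

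\section{Graph classes, weights, and tree-decompositions}\label{sec:pre}

\subsection{Block-stable classes and subcriticality}
Graphs are finite and simple, and $K_2$ counts as $2$-connected. A class $\cG$ is \emph{block-stable} if it contains $K_2$ and a graph lies in $\cG$ exactly when all its $2$-connected components do. It is \emph{addable} if it contains $K_1$ and is closed under disjoint unions and under adding an edge between two components. An addable minor-closed class is block-stable.

Let $\cC$ and $\cB$ be the classes of connected and of $2$-connected graphs in a block-stable class $\cG$. We use the language of species~\cite{BLL}: $Z_\cX$ is the cycle index sum of $\cX$, the class $\cX^\bullet$ has one distinguished vertex, and $\cX'$ is the derived class, so that $Z_{\cX'}=\partial Z_\cX/\partial s_1$. The exponential generating functions of $\cC^\bullet$ and $\cB$ satisfy
\begin{equation}\label{eq:lab}
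C^\bullet(z)=z\exp\big(B'(C^\bullet(z))\big).
\end{equation}
The ordinary generating function $f(z)$ of unlabelled rooted connected graphs satisfies
\begin{equation}\label{eq:unl}
f(z)=z\exp\big(g(f(z),z)+A(z)\big),
\end{equation}
where
$$
g(y,z)=Z_{\cB'}(y,f(z^2),f(z^3),\ldots),\qquad
A(z)=\sum_{i\ge2}\frac1i\,g(f(z^i),z^i).
$$
We also put $q(z)=Z_\cC(0,z^2,z^3,\ldots)$.

\begin{definition}[\cite{DFKKR}]\label{def:sub}
The class $\cG$ is \emph{subcritical in the labelled setting} if $C^\bullet(\rho)<\eta$, where $\rho>0$ and $\eta$ are the radii of convergence of $C^\bullet$ and $B$. It is \emph{subcritical in the unlabelled setting} if the radius of convergence $\rho$ of $f$ is positive, $g$ is analytic at $(f(\rho),\rho)$, and the radii of convergence of $A$ and $q$ exceed $\rho$.
\end{definition}

We need the following result of~\cite[Sections 4.2 and 5.2]{DFKKR}. Its aperiodicity hypothesis is automatic here, since a block-stable class contains all trees.

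\begin{thm}[\cite{DFKKR}]\label{thm:DFKKR}
If $\cG$ is subcritical in the labelled setting, then the number of its labelled graphs on $n$ vertices is $c\,n^{-5/2}\rho^{-n}n!\,(1+o(1))$ for some $c>0$. If $\cG$ is subcritical in the unlabelled setting, then the number of its unlabelled graphs on $n$ vertices is $c\,n^{-5/2}\rho^{-n}(1+o(1))$ for some $c>0$. Both statements also hold for connected graphs, with other constants $c$.
\end{thm}

\subsection{Weights}
Our structures are graphs that may carry distinguished vertices, sets and orderings. Some vertices may be \emph{pins}. These are ordered, carry no label, and are fixed by isomorphisms. The other vertices are \emph{atoms}, and the \emph{size} of a structure is its number of atoms. Classes of structures are closed under relabelling of the atoms. We write $m\cX$ for the sum of $m$ copies of $\cX$, and $\cX_{\le r}$, $\cX_{>r}$ for restrictions of the size. The classes $\cX^{\bullet\bullet}$ and $\cX^{\bullet\bullet\bullet}$ have an ordered pair, respectively triple, of distinct distinguished atoms.

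To treat the two settings at once, we fix a sequence $(s_1,s_2,\ldots)$ and a number $\theta<1$ in one of the following ways.
\begin{itemize}
\item \emph{Labelled weight.} Choose $y>0$, and put $s_1=y$, $s_i=0$ for $i\ge2$, and $\theta=0$.
\item \emph{Unlabelled weight.} Choose a non-empty countable set of colours $a$ with weights $x_a>0$ such that $\sum_a x_a<\infty$ and $\theta:=\sup_a x_a<1$. Put $s_i=\sum_a x_a^i$.
\end{itemize}
For $u\ge1$ define
$$
\omega_u(\cX)=Z_\cX(us_1,u^2s_2,u^3s_3,\ldots)\in[0,\infty],\qquad \omega=\omega_1 .
$$
This is a power series in $u$ with non-negative coefficients, in which $u$ marks the size. For a labelled weight it is the exponential generating function of $\cX$ at $uy$. For an unlabelled weight, P\'olya's theorem identifies it with a sum over the isomorphism types of structures with coloured atoms, in which an atom of colour $a$ contributes a factor $ux_a$.

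A map between classes is \emph{natural} if it preserves the set of atoms and commutes with relabelling. We write $\cX\preceq\cY$ if there is a natural map from a subclass of $\cY$ onto $\cX$.

\begin{lem}\label{lem:rules}
For either kind of weight, $\omega_u$ is additive and multiplicative, and the following hold.
\begin{itemize}
\item[(a)] If $\cX\preceq\cY$, then $\omega_u(\cX)\le\omega_u(\cY)$.
\item[(b)] If there is a natural map $\cX\to\cY$ whose fibres have at most $m$ elements, then $\omega_u(\cX)\le m\,\omega_u(\cY)$.
\item[(c)] If $\cX$ has no structure of size $0$ and $u\theta<1$, then
$$\omega_u(\Set(\cX))\le\exp\big(\omega_u(\cX)/(1-u\theta)\big).$$
\item[(d)] If each structure of $\cX$ carries a sequence of $j$ distinct atoms, then turning these atoms into pins divides $\omega(\cX)$ by $s_1^j$.
\end{itemize}
\end{lem}

\begin{proof}
Cycle index sums are additive and multiplicative. This also gives (d), because $\cX$ is the product of the pinned class with $j$ single atoms. For a labelled weight, (a) and (b) follow by counting structures on a fixed set of atoms, and (c) is an equality.

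For an unlabelled weight, a natural map induces a weight-preserving map on coloured isomorphism types. The induced map is onto in (a) and has fibres of size at most $m$ in (b). In (c) the left side is $\prod(1-x)^{-1}$, where $x$ runs through the weights of the coloured types in $\cX$. Each of these satisfies $x\le u\theta$, so $-\log(1-x)\le x/(1-u\theta)$.
\end{proof}

\subsection{Flaps and reducible classes}\label{sec:flaps}
For a vertex set $D$ of a graph $G$, let $N(D)$ be the set of vertices outside $D$ that have a neighbour in $D$, and let $N[D]=D\cup N(D)$. We call $D$ \emph{connected} if it is non-empty and $G[D]$ is connected, and we identify components with their vertex sets. A \emph{flap} is a connected set $D$ such that $G-N[D]$ has a component $E$ with $N(E)=N(D)$. Its \emph{order} is $|N(D)|$. In other words, flaps are the full components of minimal separators.

The next lemma is a form of known facts on minimal triangulations~\cite{PS,BT}. We include the short proof.

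\begin{lem}\label{lem:dec}
Let $G$ be a connected graph of tree-width at most $w$. Then $G$ has a tree-decomposition with bags of size at most $w+1$ and with the following property. If $\cD(G)$ denotes the set of all components of the graphs $G-\Omega$, where $\Omega$ runs through the bags, then for each $D\in\cD(G)$:
\begin{itemize}
\item[(a)] there is a bag $\Omega(D)$ with $N(D)\subsetneq\Omega(D)\subseteq N[D]$;
\item[(b)] $D$ is a flap of order at most $w$.
\end{itemize}
\end{lem}

\begin{proof}
Among the chordal graphs on $V(G)$ that contain $G$ and have no clique of size $w+2$, let $H$ have the fewest edges. The maximal cliques of $H$ are the bags of a tree-decomposition of $H$, and hence of $G$.

Let $S$ be a clique of $H$. Consider the union of $H[S]$ and the graphs $H[N_G[D]]$, where $D$ runs through the components of $G-S$. It is glued from chordal graphs along cliques, so it is chordal. It also lies between $G$ and $H$, so it equals $H$. Thus
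\begin{itemize}
\item[$(*)$] $G-S$ and $H-S$ have the same components, and each of these has the same neighbourhood in $G$ as in $H$.
\end{itemize}

Let $D$ be a component of $G-\Omega_0$ for a bag $\Omega_0$, and let $S=N(D)\subseteq\Omega_0$. The bags meeting $D$ form a subtree of the decomposition tree. So do the bags containing $s$, for each $s\in S$. These subtrees intersect pairwise, so by the Helly property some bag $\Omega$ contains $S$ and meets $D$. As $\Omega$ is a clique of $H$, property $(*)$ gives $\Omega\subseteq N[D]$. This proves (a).

It follows that $|S|\le w$ and that $S$ is not a maximal clique. So $\Omega_0\setminus S$ is non-empty. It lies in one component $E\ne D$ of $H-S$, and $N_H(E)=S$. By $(*)$, the set $E$ is a component of $G-S$ with $N_G(E)=S$. This proves (b).
\end{proof}

For each graph we fix such a decomposition and a choice of the bags $\Omega(D)$. The components of $G[D\setminus\Omega(D)]$ are called the \emph{children} of $D$. They are components of $G-\Omega(D)$, so they belong to $\cD(G)$, and they are strictly smaller than $D$.

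\begin{definition}\label{def:red}
Let $\cB$ be a class of connected graphs with at least two vertices and tree-width at most $w$. We call $\cB$ \emph{reducible} if there is an integer $L$ such that the following hold for every $G\in\cB$ and every flap $D$ of $G$ of order at most $w$.
\begin{itemize}
\item[(R1)] There are a graph $G'\in\cB$ and a connected set $F$ of $G'$ such that $|F|\le L$, $G'-F=G-D$ and $N_{G'}(F)=N_G(D)$.
\item[(R2)] There is a graph $G'\in\cB$ in which $D$ is a flap, and which arises from $G[N[D]]$ by adding at most $L$ vertices, none adjacent to $D$, and possibly changing the edges inside $N(D)$.
\end{itemize}
\end{definition}

Thus either side of a small minimal separator can be exchanged for one of bounded size without leaving the class.

\section{Tools for the asymptotic analysis}\label{sec:tools}

Throughout this section $\cB$ is a reducible class, with parameters $w$ and $L$, and $\omega$ is a labelled or an unlabelled weight. Our aim is the following result.

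\begin{thm}\label{thm:key}
If $\omega(\cB^{\bullet\bullet})<\infty$, then $\omega_u(\cB)<\infty$ for some $u>1$.
\end{thm}

\subsection{Cutting and gluing}\label{sec:glue}
Let $G\in\cB$ and $D\in\cD(G)$. We denote by $[D]$ the graph $G[N[D]]$ without the edges inside $N(D)$. Its atoms are the vertices of $D$, and its pins are the vertices of $N(D)$ in some order. Let $\cF$ be the class of all structures obtained in this way, for all $G$, all $D$ and all orders.

Suppose that also $D'\in\cD(G)$ and $D'\subseteq D$. The \emph{context} $[D,D']$ arises from $[D]$ by deleting $D'$ and distinguishing the vertices of $N(D')$ in some order. These vertices may be pins or atoms. The context has size $|D\setminus D'|$, which is $0$ when $D'=D$. We recover $[D]$ by identifying the pins of $[D']$ with the distinguished sequence of $[D,D']$. Let $\cK$ be the class of all contexts.

A \emph{node} is a graph on an ordered set of at most $w+1$ vertices, an initial segment of which are pins. The class $\cN$ of nodes has finitely many isomorphism types. The node of $D$ is $G[\Omega(D)]$ without the edges inside $N(D)$, with $N(D)$ as its pins.

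Let $m$ be the number of sequences of distinct elements of $\{1,\ldots,w+1\}$. A structure in $\cF$ can be attached to a node, by identifying its pins with distinct vertices of the node, in at most $m$ ways. The structure $[D]$ consists of the node of $D$ with the children of $D$ attached. Likewise $G$ consists of any bag $\Omega$, viewed as a node without pins, with the components of $G-\Omega$ attached. Hence
\begin{equation}\label{eq:top}
\cB\preceq\cN\cdot\Set(m\cF).
\end{equation}
Relations of this kind only assert that every structure on the left is the result of some gluing. A structure may arise in many ways, gluings that leave the class are discarded, and the chosen decompositions need not be invariant under isomorphism.

Iterating this description, we see that a connected graph with $n$ vertices and tree-width at most $w$ is determined by a plane rooted tree with at most $n$ vertices, each carrying a node and a way of attaching it to its parent. Reducibility plays no role here. We obtain the following well-known bound.

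\begin{lem}\label{lem:small}
For fixed $w$, the number of unlabelled connected graphs with $n$ vertices and tree-width at most $w$ is at most exponential in $n$.
\end{lem}

\subsection{Completing a piece}
We now bound the weight of the pieces. The point is that each cut costs one marked vertex, whatever the size of the separator.

\begin{lem}\label{lem:fill}
There is a constant $c_0$, depending only on $w$ and $L$, such that with $c_1=c_0\max\{1,s_1^{-2L-w}\}$ we have
$$
\omega(\cK)\le c_1\,\omega(\cB^{\bullet\bullet}),\qquad
\omega(\cF)\le c_1\,\omega(\cB^{\bullet}),\qquad
\omega(\cF^\bullet)\le c_1\,\omega(\cB^{\bullet\bullet}).
$$
\end{lem}

\begin{proof}
Call a vertex set \emph{small} if it is connected, has at most $L$ vertices and has at most $w$ neighbours. In any graph, a vertex $v$ lies in at most $2^{L+w}$ small sets (compare~\cite{FV}). To see this, order the vertices and start from $\{v\}$. Repeatedly take the first undecided neighbour of the current set, and decide whether to include it. A small set containing $v$ is found after fewer than $L+w$ decisions.

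Let $\cY$ be the class of tuples $(G',E,D^*,F,a,b)$, with all vertices of $G'$ as atoms, where
\begin{itemize}
\item $G'\in\cB$, the sets $E$ and $F$ are small in $G'$, $a\in E$ and $b\in F$;
\item $D^*\ne E$ is a component of $G'-N(E)$ that contains $F$, and at most $L+w$ vertices lie outside $D^*$;
\item each of the sets $V(G')\setminus D^*$, $F$ and $N(F)$ is equipped with an ordering.
\end{itemize}
Given $(G',a,b)$, there are at most $2^{L+w}$ choices for each of $E$ and $F$. The set $D^*$ is then the component of $G'-N(E)$ containing $b$, and the number of orderings is bounded. By Lemma~\ref{lem:rules}(b), $\omega(\cY)\le c_0\,\omega(\cB^{\bullet\bullet})$ for a suitable $c_0$.

From a tuple in $\cY$ we form a structure as follows. Delete $F$, all vertices outside $D^*\cup N(E)$, and all edges inside $N(E)$. Make the vertices of $N(E)$ the pins, and distinguish the sequence $N(F)$. At most $2L+w$ vertices cease to be atoms, and these vertices are ordered. By parts (d) and (a) of Lemma~\ref{lem:rules}, the resulting structures have total weight at most $\max\{1,s_1^{-2L-w}\}\,\omega(\cY)$.

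It remains to check that every context $[D,D']$ is among them. Apply (R1) to $D'$, replacing it by a small set $F$. Since $F$ is connected and has the same neighbourhood as $D'$, the set $D^*=(D\setminus D')\cup F$ is connected and has the same neighbourhood as $D$. Nothing has changed outside $D$, so $D^*$ is a flap of order at most $w$ in a graph of $\cB$. Apply (R2) to $D^*$. In the resulting graph $G'\in\cB$ there is a component $E\neq D^*$ of $G'-N(D^*)$ with $N(E)=N(D^*)$. It consists of added vertices, so it is small. The set $F$ is still small, because no added vertex is adjacent to it. With any $a\in E$, any $b\in F$ and suitable orderings, we get a tuple in $\cY$ that yields $[D,D']$.

The other two bounds follow in the same way from (R2) alone, with no set $F$. For $\cF^\bullet$, the vertex $b$ is the distinguished atom. For $\cF$ there is no vertex $b$. In that case $G'-N(E)$ has at most $L+w+1$ components, so the number of choices for $D^*$ is again bounded.
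\end{proof}

\subsection{Exponential tails}

\begin{proof}[Proof of Theorem~\ref{thm:key}]
Fix $u_0>1$ with $u_0\theta<1$, and put $\kappa=m/(1-u_0\theta)$. By Lemma~\ref{lem:rules}(c),
\begin{equation}\label{eq:set}
\omega_u(\Set(m\cX))\le\exp\big(\kappa\,\omega_u(\cX)\big)\qquad(\cX\subseteq\cF,\ 1\le u\le u_0).
\end{equation}
Every graph in $\cB$ has at least two vertices, so $\cB^\bullet\preceq\cB^{\bullet\bullet}$. Hence $\omega(\cF)$ and $\omega(\cK)$ are finite by Lemma~\ref{lem:fill}. We choose, in this order, a number $M$, a number $\eps\in(0,1/3]$ and a positive integer $r$ such that
\begin{gather*}
M>\omega(\cK)\,\omega(\cN)\exp(\kappa\,\omega(\cF)),\qquad
9Mm^2\eps\,e^{3\kappa\eps}\le1,\\
\omega(\cF_{>r})<\eps,\qquad \omega(\cK_{>r})<\eps .
\end{gather*}
Define
$$
\cR=\cK_{\le r}\cdot\cN\cdot\Set(m\cF_{\le r}).
$$
By~\eqref{eq:set} we have $\omega(\cR)<M$. Moreover $\omega_{u_0}(\cR)<\infty$, because $\omega_{u_0}(\cX_{\le r})\le u_0^r\,\omega(\cX)$ for every class $\cX$.

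\smallskip
\emph{Decomposition.} Call a flap \emph{heavy} if it has more than $r$ vertices, and \emph{light} otherwise. Let $G\in\cB$, let $D\in\cD(G)$ be heavy, and put $D_0=D$. As long as $D_i$ has exactly one heavy child $D'$, and this child satisfies $|D\setminus D'|\le r$, put $D_{i+1}=D'$. Let $D_j$ be the last set obtained. Then $|D\setminus D_j|\le r$. So the context $[D,D_j]$, the node of $D_j$ and the light children of $D_j$ together form a structure in $\cR$. Exactly one of the following cases occurs.
\begin{itemize}
\item[(I)] $D_j$ has no heavy child. Let $\cF^*$ be the class of all structures $[D]$ that arise in this case. Then $\cF^*\subseteq\cF_{>r}$ and $\cF^*\preceq\cR$.
\item[(II)] $D_j$ has exactly one heavy child $D'$, and $|D\setminus D'|>r$. Let $\cK^*$ be the class of all contexts $[D,D']$ that arise in this case. Then $\cK^*\subseteq\cK_{>r}$. Also $\cK^*\preceq m\cR$, where the factor $m$ records the sequence $N(D')$ in the node of $D_j$.
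\item[(III)] $D_j$ has at least two heavy children.
\end{itemize}
Let $\cH_n$ be the class of structures in $\cF$ whose size lies in $(r,n]$. The children of $D_j$ are smaller than $D$, so the three cases give
\begin{equation}\label{eq:rec}
\cH_{n+1}\preceq\cF^*+\cK^*\cdot\cH_n+\cR\cdot(m\cH_n)^2\cdot\Set(m\cH_n).
\end{equation}

\emph{Choice of $u$.} The power series $\omega_u(\cR)$, $\omega_u(\cF^*)$ and $\omega_u(\cK^*)$ converge at $u_0$, since $\cF^*\preceq\cR$ and $\cK^*\preceq m\cR$. They are therefore continuous on $[1,u_0]$. At $u=1$ they are smaller than $M$, $\eps$ and $\eps$, respectively. Fix $u\in(1,u_0]$ at which these three bounds still hold.

\smallskip
\emph{Induction.} Put $h_n=\omega_u(\cH_n)$, so that $h_r=0$. By~\eqref{eq:set} and~\eqref{eq:rec},
$$
h_{n+1}\le\eps+\eps h_n+Mm^2h_n^2\,e^{\kappa h_n}.
$$
If $h_n\le3\eps$, then each of the three terms on the right is at most $\eps$. Hence $h_n\le3\eps$ for all $n\ge r$, and
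$$
\omega_u(\cF)\le u^r\omega(\cF)+3\eps<\infty .
$$
Now~\eqref{eq:top} and~\eqref{eq:set} give $\omega_u(\cB)<\infty$.
\end{proof}

\section{Reducible classes: the labelled case}\label{sec:lab}

\subsection{Subcriticality}

\begin{thm}\label{thm:lab}
A block-stable class of bounded tree-width whose $2$-connected graphs form a reducible class is subcritical in the labelled setting.
\end{thm}

\begin{proof}
The radius of convergence $\rho$ of $C^\bullet$ is positive by Lemma~\ref{lem:small}. Since $K_2\in\cB$, equation~\eqref{eq:lab} gives $C^\bullet(z)\ge z\exp(C^\bullet(z))$ for $0<z<\rho$. Hence $\rho\le1/e$, and $\tau=C^\bullet(\rho)$ is finite.

Differentiating~\eqref{eq:lab} and dropping a non-negative term, we get
$$
C^\bullet(z)\,B''(C^\bullet(z))\le1\qquad(0<z<\rho).
$$
By monotone convergence, $\tau B''(\tau)\le1$. For the labelled weight with $y=\tau$ we thus have $\omega(\cB^{\bullet\bullet})=\tau^2B''(\tau)<\infty$. By Theorem~\ref{thm:key}, $B(u\tau)<\infty$ for some $u>1$. This means that $\tau<\eta$.
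\end{proof}

\subsection{The rate of divergence}
The next statement concerns any reducible class, whether or not its graphs are $2$-connected.

\begin{prop}\label{prop:rate}
Let $\cB$ be a reducible class whose exponential generating function $B(y)$ has finite radius of convergence $\eta$. Then $B''(\eta)=\infty$ and
$$
\limsup_{y\to\eta^-}\,(\eta-y)^{1/2}B''(y)>0 .
$$
In particular, if $[y^n]B(y)\sim c\,n^{-\alpha}\eta^{-n}$ with $c>0$, then $\alpha\le5/2$.
\end{prop}

\begin{proof}
Lemma~\ref{lem:small} gives $\eta>0$, and Theorem~\ref{thm:key} with $y=\eta$ gives $B''(\eta)=\infty$. If $B'(\eta)=\infty$, then $B''$ is not integrable at $\eta$, and the limit superior is infinite. So assume that $B'(\eta)<\infty$.

Given three vertices of a graph $G\in\cB$, choose a bag containing each of them, and let $\Omega$ be the median of these three bags in the decomposition tree. Each component of $G-\Omega$ contains at most one of the three vertices. Therefore
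$$
\cB^{\bullet\bullet\bullet}\preceq\cN\cdot\big((w+1)+m\cF^\bullet\big)^3\cdot\Set(m\cF),
$$
where the summand $w+1$ records the position of a distinguished vertex lying in $\Omega$. By Lemmas~\ref{lem:rules} and~\ref{lem:fill}, and since $B'$ is bounded, there is a constant $c_2$ such that
$$
B'''(y)\le c_2\big(1+B''(y)\big)^3\qquad(\eta/2\le y<\eta).
$$
Dividing by the cube and integrating from $y$ to $\eta$, we obtain $(1+B''(y))^{-2}\le2c_2(\eta-y)$. This proves the bound. Finally, $\alpha>5/2$ would imply $B''(y)=o((\eta-y)^{-1/2})$.
\end{proof}

The exponent cannot be improved. For outerplanar graphs, $B'$ has a square-root singularity~\cite[Section 6.2]{DFKKR}.

\section{Reducible classes: the unlabelled case}\label{sec:unl}

Here we use as colours the rooted connected graphs that hang from the vertices of a block.

\begin{thm}\label{thm:unl}
A block-stable class of bounded tree-width whose $2$-connected graphs form a reducible class is subcritical in the unlabelled setting.
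\end{thm}

\begin{proof}
The radius of convergence $\rho$ of $f$ is positive by Lemma~\ref{lem:small}. As in the labelled case, $f(z)\ge z\exp(f(z))$ for $0<z<\rho$. So $\rho\le1/e$, and $\tau=f(\rho)$ is finite. Differentiating~\eqref{eq:unl} and dropping non-negative terms gives $f(z)g_y(f(z),z)\le1$ for $0<z<\rho$. By monotone convergence,
\begin{equation}\label{eq:gy}
\tau\,g_y(\tau,\rho)\le1 .
\end{equation}

Take as colours the unlabelled rooted connected graphs of the class, and give a graph with $n$ vertices the weight $\rho^n$. This is an unlabelled weight with $\theta=\rho$ and $s_i=f(\rho^i)$. By~\eqref{eq:gy},
$$
\omega(\cB^{\bullet\bullet})=s_1^2\,\frac{\partial^2Z_\cB}{\partial s_1^2}(s_1,s_2,\ldots)=\tau^2g_y(\tau,\rho)<\infty .
$$
Theorem~\ref{thm:key} provides $u>1$ with $\omega_u(\cB)<\infty$. Fix $v\in(1,u)$. A graph with $n$ vertices has $n$ rootings and $nv^n=O(u^n)$, so $\omega_v(\cB^\bullet)<\infty$ by Lemma~\ref{lem:rules}(b). Thus
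\begin{equation}\label{eq:fin}
Z_\cB(vs_1,v^2s_2,\ldots)<\infty,\qquad Z_{\cB'}(vs_1,v^2s_2,\ldots)<\infty .
\end{equation}

Next we claim that some $z_1>\rho$ satisfies
\begin{equation}\label{eq:z1}
f(z_1^i)\le v^is_i\qquad\text{for all }i\ge2 .
\end{equation}
Write $f(z)=z\varphi(z)$. The function $\varphi$ is at least $1$ and uniformly continuous on $[0,\rho]$. As $z_1$ decreases to $\rho<1$, the differences $z_1^i-\rho^i$ tend to $0$ uniformly in $i$. So for $z_1$ close enough to $\rho$ we have $z_1^2<\rho$, $z_1\le v^{1/2}\rho$, and $\varphi(z_1^i)\le v\varphi(\rho^i)$ for all $i\ge2$. Then $f(z_1^i)\le v^{i/2+1}f(\rho^i)\le v^is_i$, as claimed.

We can now check the remaining conditions of Definition~\ref{def:sub}. By~\eqref{eq:fin} and~\eqref{eq:z1} we have $g(v\tau,z_1)<\infty$. Since $g$ has non-negative coefficients, it is analytic at $(\tau,\rho)$.

The series $h(z)=g(f(z),z)$ has no constant term, and $zh(z)$ is dominated coefficient-wise by $f(z)$. Hence $A(z)=\sum_{i\ge2}h(z^i)/i$ converges for $|z|<\sqrt\rho$, and $\sqrt\rho>\rho$.

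Finally, the dissymmetry theorem for graphs~\cite[Section 4.2]{BLL} states that
$$
\cC+\cC^\bullet\cdot(\cB'\circ\cC^\bullet)=\cC^\bullet+\cB\circ\cC^\bullet .
$$
Take cycle index sums, and substitute $0$ for the first variable and $z^i$ for the $i$th variable when $i\ge2$. Then $Z_{\cC^\bullet}$ vanishes, and we get $q(z)=Z_\cB(0,f(z^2),f(z^3),\ldots)$. So $q(z_1)<\infty$ by~\eqref{eq:fin} and~\eqref{eq:z1}.
\end{proof}

\section{Examples of reducible graph classes}\label{sec:ex}

Counting monadic second-order logic (CMSO) allows quantification over vertices, edges and sets of these, and can test the cardinality of a set modulo a fixed integer. The following is our main result.

\begin{thm}\label{thm:main}
Let $\cG$ be a block-stable class of bounded tree-width that satisfies at least one of the following conditions:
\begin{itemize}
\item[(i)] $\cG$ is closed under edge contractions;
\item[(ii)] $\cG$ is closed under topological minors;
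\item[(iii)] $\cG$ is definable in CMSO.
\end{itemize}
Then $\cG$ is subcritical in the labelled and in the unlabelled setting. The numbers of its labelled and unlabelled graphs on $n$ vertices are
$$
c\,n^{-5/2}\gamma^n\,n!\,(1+o(1))\qquad\text{and}\qquad
\widetilde c\,n^{-5/2}\,\widetilde\gamma^{\,n}\,(1+o(1)),
$$
respectively, for positive constants $c,\gamma,\widetilde c,\widetilde\gamma$. The same holds for its connected graphs, with other constants $c$ and $\widetilde c$.
\end{thm}

Condition (i) covers all graphs of tree-width at most $k$, the planar ones among them, and the chordal ones among them. Condition (iii) covers, for instance, the bipartite, the triangle-free and the $3$-colourable graphs of tree-width at most $k$.

By Theorems~\ref{thm:DFKKR}, \ref{thm:lab} and~\ref{thm:unl}, it suffices to show in each case that the class $\cB$ of $2$-connected graphs in $\cG$ is reducible. We do this in the next two subsections. Let $w$ be a bound on the tree-width.

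\subsection{Classes closed under contractions or topological minors}

\begin{lem}\label{lem:2conn}
Let $D$ be a flap of a $2$-connected graph $G$. Put $S=N(D)$, and let $E\ne D$ be a component of $G-S$ with $N(E)=S$.
\begin{itemize}
\item[(a)] The graph $G[D\cup S\cup E]$ is $2$-connected.
\item[(b)] Replace $D$ by a connected set $F$ with $N(F)=S$ such that, for each $x\in F$, every component of $F-x$ has a neighbour in $S$. The resulting graph is $2$-connected.
\end{itemize}
\end{lem}

\begin{proof}
Since $S$ separates $D$ from $E$, we have $|S|\ge2$.

(a) Deleting a vertex $x\in S$ leaves a connected graph, since $D$ and $E$ are both adjacent to every vertex of $S\setminus\{x\}$. If we delete $x\in D$, then $S\cup E$ stays connected. Every component of $G[D]-x$ has a neighbour in $S$, because $x$ is not a cut-vertex of $G$. The case $x\in E$ is symmetric.

(b) The graph $G-D$ is connected, since $S\cup E$ is connected and every component of $G-S$ has a neighbour in $S$. So no vertex of $F$ is a cut-vertex. If $x\notin F$, then any path of $G-x$ between two vertices outside $D$ can be rerouted through $F$ instead of $D$. Moreover, $F$ has a neighbour in $S\setminus\{x\}$. So $x$ is not a cut-vertex either.
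\end{proof}

Let $G\in\cB$, let $D$ be a flap of order at most $w$, and let $S$ and $E$ be as in the lemma.

Suppose that (i) holds. For (R1), contract $D$ to a single vertex. The result is $2$-connected by Lemma~\ref{lem:2conn}(b). For (R2), contract $E$ to a single vertex, and contract each component of $G-S$ other than $D$ and $E$ into one of its neighbours in $S$. The result is $G[D\cup S\cup E]$ with $E$ contracted and possibly with further edges inside $S$. It is $2$-connected by part (a), followed by part (b) applied to the flap $E$. So $\cB$ is reducible with $L=1$.

Suppose that (ii) holds. For each $s\in S$ choose a neighbour $s'\in D$, and let $T$ be a minimal subtree of $G[D]$ containing all the vertices $s'$. Delete the vertices of $D$ outside $T$. Of the edges meeting $D$, keep only those of $T$ and the edges $ss'$. Then suppress the vertices of degree $2$ in $T$ that are not of the form $s'$. This gives a topological minor of $G$ in which $D$ is replaced by a tree with at most $2w$ vertices, all of whose leaves have a neighbour in $S$. It is $2$-connected by Lemma~\ref{lem:2conn}(b), which proves (R1). For (R2), apply the same operation to the flap $E$ of $G[D\cup S\cup E]$. So $\cB$ is reducible with $L=2w$.

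\subsection{Definable classes}
For graphs $X$ and $Y$ with $k$ pins each, where $X$ has no edge between pins, let $X\oplus Y$ be obtained by identifying corresponding pins. Courcelle's recognisability theorem~\cite{Cou} implies the following. For every CMSO sentence $\psi$ and every $k$, the graphs $X$ fall into finitely many equivalence classes such that, for equivalent $X_1,X_2$ and every $Y$, the graph $X_1\oplus Y$ satisfies $\psi$ if and only if $X_2\oplus Y$ does.

Suppose that (iii) holds. Since $2$-connectivity is definable, some sentence $\psi$ defines $\cB$. For each $k\le w$, refine the equivalence classes according to two further properties of $X$:
\begin{itemize}
\item whether the atoms form a connected set;
\item whether the graph induced on the atoms has a component adjacent to all pins.
\end{itemize}
Choose a representative in each refined class, and let $L$ be the largest size of a representative.

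Let $D$ be a flap of order at most $w$ in $G\in\cB$, and take the vertices of $N(D)$ as pins. The two sides of $N(D)$ are $G[N[D]]$ and $G-D$. When one side is replaced, the edges inside $N(D)$ are assigned to the other side. Replacing the first side by its representative gives (R1), and replacing the second gives (R2). This completes the proof of Theorem~\ref{thm:main}.\qed

\subsection{Minor-closed classes}

\begin{cor}\label{cor:noy}
An addable minor-closed class with a planar excluded minor is subcritical in the labelled and in the unlabelled setting. Moreover, an addable minor-closed class excludes a planar graph if and only if all its addable minor-closed subclasses are subcritical in the labelled setting.
\end{cor}

\begin{proof}
A minor-closed class that excludes a planar graph has bounded tree-width~\cite{RS}. So Theorem~\ref{thm:main}(i) applies to it and to its addable minor-closed subclasses. Any other class contains the class of planar graphs, which is addable and minor-closed. The number of labelled planar graphs is asymptotic to $c\,n^{-7/2}\gamma^nn!$~\cite{GN}, so by Theorem~\ref{thm:DFKKR} that class is not subcritical.
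\end{proof}

\subsection{Bounded tree-width alone is not enough}

\begin{prop}\label{prop:counter}
There is a block-stable class of outerplanar graphs that is subcritical in neither setting.
\end{prop}

\begin{proof}
There are $4^{n-o(n)}$ triangulations of an $n$-gon, and only $2^{n+o(n)}$ of them have a non-trivial automorphism. So, if $n_0$ is large, we can choose for each $n\ge n_0$ exactly $a_n=\lceil2^nn^{-4}\rceil$ pairwise non-isomorphic triangulations without non-trivial automorphisms. Let $\cB$ consist of these graphs and $K_2$. Then
$$
g(y,z)=B'(y)=y+\sum_{n\ge n_0}na_ny^{n-1},
$$
and this series has radius of convergence $1/2$. For $0\le y\le1/2$ and large $n_0$,
$$
yB''(y)\le\frac12+2\sum_{n\ge n_0}n^2a_n2^{-n}<1 .
$$
In either setting, subcriticality would give a solution $\tau<1/2$ of $\tau B''(\tau)=1$. Indeed, otherwise the implicit function theorem would continue the solution of~\eqref{eq:lab} or~\eqref{eq:unl} analytically through $\rho$, contrary to Pringsheim's theorem.
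\end{proof}

We have not decided whether closure under subgraphs can replace conditions (i)--(iii) of Theorem~\ref{thm:main}.

\section{Limit laws}\label{sec:limit}

Several limit theorems have been proved under the sole assumption of subcriticality. By Theorem~\ref{thm:main} they now apply to all the classes above, and in particular to the graphs of tree-width at most $k$.

\begin{cor}
Let $\cG$ be as in Theorem~\ref{thm:main}, and let $G_n$ be uniformly distributed on the labelled, or on the unlabelled, connected graphs of $\cG$ with $n$ vertices.
\begin{enumerate}
\item For a suitable constant $\lambda>0$, the graph $G_n$ with distances multiplied by $\lambda n^{-1/2}$ converges in distribution to the Brownian continuum random tree in the Gromov--Hausdorff topology.
\item The sequence $G_n$ converges in the Benjamini--Schramm sense.
\item For fixed $d$, the number of vertices of degree $d$ in $G_n$ has mean $\mu_dn+O(1)$ and variance $\sigma_d^2n+O(1)$ for some constants $\mu_d$ and $\sigma_d$. It is asymptotically normal if $\sigma_d>0$.
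\end{enumerate}
\end{cor}

\begin{proof}
For subcritical classes, (1) is due to Panagiotou, Stufler and Weller~\cite{PSW} in the labelled setting and to Stufler~\cite{Stu} in the unlabelled setting. Statement (2) is proved in~\cite{GWlim} (see also~\cite{Stu}), and (3) in~\cite[Section 8]{DFKKR}.
\end{proof}

\end{document}
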